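\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cro}{cr}

\title{Recognising real quadratic fields from their modular links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classes of primitive quadratic forms of a positive discriminant $D$ define a finite collection $\Lambda_D$ of periodic orbits of the modular geodesic flow, hence a link in the complement of a trefoil in $\Sph^3$.

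We forget the trefoil, the flow, and the labels and orientations of the components. We prove that the isotopy class of $\Lambda_D$ in $\Sph^3$ still determines $D$, with finitely many exceptions. Thus all but finitely many real quadratic fields are classified by their links.

This follows from a rigidity theorem for Lorenz links: once four explicit words occur in a link, its isotopy class determines its partial quotients below a corresponding threshold. The proof uses linking numbers to single out two auxiliary knots, relative to which each component spells out its continued fraction in a free group.
\end{abstract}

\maketitle

\renewcommand{\contentsname}{Plan of the paper}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Context and motivation}

The manifold $\U=\PSL_2(\Z)\backslash\PSL_2(\mathbb{R})$ carries the geodesic flow of the modular orbifold, and embeds in $\Sph^3$ as the complement of a trefoil. The periodic orbits are the \emph{modular knots}, and their finite unions are the \emph{modular links}. A modular knot is indexed by a primitive hyperbolic conjugacy class of $\PSL_2(\Z)$, that is by a primitive cyclic word
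\begin{equation}\label{eq:word}
A=R^{e_0}L^{e_1}\cdots R^{e_{2t-2}}L^{e_{2t-1}}
\qquad\text{in}\qquad
R=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad L=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\end{equation}
We call the factors of \eqref{eq:word} its \emph{syllables}. Their exponents $e_k\ge1$ are the partial quotients of the attractive fixed point of $A$. The \emph{discriminant} of $A$ will mean that of the primitive integral quadratic polynomial vanishing at this point.

Each non-square positive $D\equiv 0,1 \bmod 4$ thus defines a modular link $\Lambda_D$, whose components are indexed by the narrow class group of the quadratic order of discriminant $D$. In particular, every real quadratic field has a link.

\'E. Ghys \cite{Ghys} proved that a modular link is isotopic to the link with the same words on the Lorenz template of J. Birman and R. Williams \cite{BW}, and raised the problem of relating the topology of these links to arithmetic. Much of the subsequent work concerns linking numbers, for which there are now combinatorial formulae \cite{Simon,Rickards} and automorphic ones \cite{DIT,Matsusaka}. P. Dehornoy \cite{Dehornoy} studied trivial knots and symmetries in relation to the class group, and the volume of $\U\setminus\Lambda_D$ was investigated numerically in \cite{BPS}.

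We are interested in recovering the arithmetic from the topology. The closest result that we know of is due to C.-L. Simon \cite{Simon}: a conjugacy class is determined by its linking numbers with all the modular knots, each labelled by its own class. We shall be given only a finite unlabelled link in $\Sph^3$.

Information is certainly lost when the trefoil is filled in. All the $R^aL^b$ are unknots, and every modular link has infinitely many codings, obtained by lengthening extremal syllables. J. Birman and I. Kofman \cite[Corollaries 2 and 3]{BK} showed that it has only finitely many up to such stabilisations, and also exhibited less obvious coincidences.

\subsection*{Recognising a discriminant}

Unless stated otherwise, isotopies are ambient isotopies of $\Sph^3$, and links carry neither labels nor orientations.

\begin{Theorem}[The link determines the discriminant]\label{Thm:main}
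There exists $D_0$ such that, for all positive discriminants $D\ge D_0$ and $D'$, the links $\Lambda_D$ and $\Lambda_{D'}$ are isotopic if and only if $D=D'$.
\end{Theorem}

Exceptions do exist: $\Lambda_D$ is the unknot $R^aL^a$ for $D=a^2+4\in\{5,8,13,29,53,173,293\}$. That no other field yields the unknot amounts to Yokoi's class number one conjecture, proved by A. Bir\'o \cite{Biro}. Our constant $D_0$ is ineffective, as it depends on Siegel's theorem.

In fact $\Lambda_D$ may be compared with any modular link whose discriminants are not enormous.

\begin{Theorem}[The link determines most of its classes]\label{Thm:classes}
Let $\eta=1/4000$ and let $D$ be large enough. Consider a modular link $\Lambda'$ isotopic to $\Lambda_D$, whose components have discriminants at most $\exp(D^\eta)$. Then a proportion at least $1-D^{-\eta}$ of the conjugacy classes of $\Lambda_D$ belong to $\Lambda'$.
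\end{Theorem}

\subsection*{Recognising a continued fraction}

The topological content of these statements is a rigidity property of modular links, or equivalently of Lorenz links. We say that a word \emph{occurs} in a component $A$ when it is a factor of the periodic word $A^\infty$.

\begin{Definition}
Let $M\ge 2$ and $n=M+2$. A modular link is \emph{$M$-rich} if each of the words
\[R^nLR^n\qquad L^nRL^n\qquad R^nL^n\qquad L^nR^n\]
occurs in some component which is not of the form $R^aL^b$. Given $M$, a syllable is \emph{small} if its exponent is less than $M$.
\end{Definition}

Two symmetries preserve isotopy classes and discriminants: the \emph{exchange} of the letters $L$ and $R$, and the \emph{inversion} $A\mapsto A^{-1}$, each applied to all the components at once.

\begin{Theorem}[Rigidity of rich links]\label{Thm:rigid}
Let $\Lambda$ be an $M$-rich modular link and $\Lambda'$ any modular link isotopic to it. After possibly applying the two symmetries to $\Lambda'$, there is a bijection $A\mapsto A'$ between their components with the following properties.
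\begin{enumerate}
\item The words $A$ and $A'$ have the same number of syllables.
\item Their small $R$-syllables are matched by a bijection preserving cyclic order and exponents.
\item Suppose that two matched syllables are followed by $L^b$ and $L^{b'}$, and then in both words by a small $R$-syllable. Then $\min(b,M)=\min(b',M)$.
\end{enumerate}
In particular $A'=A$ whenever all the syllables of $A$ are small.
\end{Theorem}

Richness is a generic condition. For $M=\lfloor(\frac12-\epsilon)\log_2 \ell\rfloor$, a uniformly random word of length $\ell$ is $M$-rich with probability tending to $1$, and its expected number of non-small syllables is $O(\ell^{1/2+\epsilon})$.

\subsection*{Finding new components by their linking numbers}

We first realise modular links as closed braids of a horseshoe, and show that isotopic links give conjugate braids. Next we consider the fixed points of the return map, among which are the knots $R^aL^b$. When the link is rich, certain of them are characterised by their linking numbers, so that Nielsen theory carries them along any isotopy. We can thus adjoin to both links the knot $R^ML$ and one other strand. The motion of a component relative to these two strands is a positive word in a free group, from which its small exponents can be read. Finally, a quantitative form of Duke's theorem shows that $\Lambda_D$ is $M$-rich with $M$ a power of $D$.

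Several of these ideas come from elsewhere. The braid is that of \cite{BW}. Separating Nielsen classes by linking numbers goes back to T. Matsuoka \cite{Matsuoka}; see the survey \cite{Boyland}. We recognise the braid axis as the shortest periodic orbit of the monodromy, in line with the theorem of S. Krishna and H. Morton \cite{KM} which locates the braid index in the Alexander polynomial. Coding the motion of three points by their alignments is classical in the three-body problem \cite{Montgomery}.

\section{Modular links as closed braids of a horseshoe}

\subsection{Conventions}

We orient $\Sph^3$ so that the crossings of the Lorenz template are positive. All linking numbers between modular knots are then positive. Hence an isotopy between modular links either preserves the orientations of all components or reverses them all. Turning every tangent vector through $\pi$ is an isotopy from a modular link to its inverse, and it reverses the orientations. So after applying the inversion if necessary, isotopic modular links are isotopic as oriented links.

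To the $k$-th syllable of \eqref{eq:word} we attach the periodic continued fraction $\xi_k=[e_k;e_{k+1},\dots]>1$. We write $t(\Lambda)$ for the total number of $R$-syllables of $\Lambda$. The bracket $[\,\cdot\,]$ of an inequality is $1$ or $0$ according to whether it holds.

\subsection{The spiral horseshoe}

Fix a large even integer $N$ and disjoint closed intervals $I_1<\dots<I_N$ inside $]0,1[$. Let $f$ map each $I_m$ affinely onto $[0,1]$, decreasingly for $m$ odd and increasingly for $m$ even. A \emph{step} is the following motion of the segment $[0,1]\subset\C$.
\begin{enumerate}
\item Translate it to $[-3,-2]$. Points further to the left are now further from the origin.
\item Turn each point $x$ anticlockwise about the origin, through an angle $\theta(x)$ which varies continuously from $\theta(0)=\pi$ to $\theta(1)=(N+1)\pi$. For $x\in I_m$ we take the angle in $]m\pi,(m+1)\pi[$ which brings it to the abscissa $f(x)$. The other points are brought to abscissae outside $[0,1]$.
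\item Compress the resulting spiral vertically onto the real axis.
\end{enumerate}
Note that after the second stage, $I_m$ lies in the upper half-plane when $m$ is odd.

Thickening this motion in the usual way gives an isotopy from the inclusion of a disc $\Disc\subset\C$ to a Smale horseshoe $F\colon\Disc\to\operatorname{int}\Disc$. The disc consists of a rectangle over $[0,1]$ and two caps. The map is affine over each $I_m$ and sends everything else into the caps. Its periodic points are one sink, in the right cap, and saddles whose abscissae are the periodic points of $f$.

We order the periodic points by their abscissae. The \emph{lap} $m(x)$ of a saddle is the index of the interval over which it lies. The saddles correspond bijectively to the periodic sequences of laps, and the braid traced by finitely many of them is the one traced by their abscissae during a step. The sink is given the lap $N$. Relative to points of smaller laps, it moves like the fixed saddle of lap $N$.

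Let $\cro(x,x')$ be the number of half-turns made by the vector from $x'$ to $x$ during one step.

\begin{Lemma}[Crossing numbers]\label{Lem:cross}
For periodic points $x<x'$ we have $\cro(x,x')\in\{m(x),m(x)+1\}$, and this number is even if and only if $Fx<Fx'$.
\end{Lemma}

\begin{proof}
During the rotation, $x$ moves on a larger circle than $x'$. So the argument of their difference stays within $\pi/2$ of the argument of $x$. The compression then moves it to the nearest multiple of $\pi$. The parity records whether the order has changed.
\end{proof}

A finite set $S$ with $F^2S=S$ traces during two steps a closed braid $\widehat S$ in the solid torus. The linking number of two components is half the sum of their crossing numbers over both steps.

\subsection{The braid of a modular link}

To the $k$-th syllable of \eqref{eq:word} associate the saddle whose successive laps are $2e_k-1,\,2e_{k+1}-1,\dots$ We always take $N$ larger than the laps of the given links, and than $2M+4$. Since odd laps reverse the order, these saddles are ordered like the $\xi_k$.

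The \emph{marked set} $S$ of $\Lambda$ consists of the saddles associated to its $R$-syllables. Those associated to its $L$-syllables form $FS$. Exchanging the letters thus replaces $S$ by $FS$, which has the same closed braid up to a shift of time.

\begin{Proposition}[The Birman--Williams braid]\label{Prop:braid}
The braid of $S$ is a positive braid on $t(\Lambda)$ strands containing a full twist, and its closure in $\Sph^3$ is $\Lambda$.
\end{Proposition}

\begin{proof}
We translate the presentation of \cite[\S5]{BW}, see also \cite[Lemma 1 and its proof]{BK}. It gives $\Lambda$ as the closure of $\beta_L\Delta\beta_R\Delta$, where $\Delta$ is the half twist on $t(\Lambda)$ strands and
\[\beta_L=\prod(\sigma_1\sigma_2\cdots\sigma_{d-1}).\]
The product runs from left to right over the strands of the Lorenz braid which begin and end in the left ear, and $d$ is the number of places by which such a strand moves. The braid $\beta_R$ is defined in the same way after exchanging the letters.

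Let $\xi$ range over the continued fractions of the $L$-syllables. The points of the left ear correspond, in decreasing order, to the numbers $\xi-j>1$ with $j\ge0$ an integer. A strand which stays in that ear goes from such a number $\zeta+1$ to $\zeta$. It moves by $d=\#\{\xi\ge\zeta\}$ places, because each $\xi\ge\zeta$ has exactly one translate in $[\zeta,\zeta+1[$.

Now place points on the positive real axis in order of decreasing $\xi$. At time $-\xi$ let the corresponding point join the unit circle at $1$, and then go around it once per unit of time. Stop at time $-1$. We read a configuration by sliding the points of the circle into its upper half, without passing through $1$, and projecting to the real axis. A point completes a turn at each of the times $-\zeta$, when there are $d$ points on the circle, and this contributes $\sigma_1\cdots\sigma_{d-1}$. Hence the motion represents $\beta_L$.

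The points on the circle have distinct arguments at all times. We may therefore move them to concentric circles whose radii decrease with $\xi$, after which the timing of the rotations is irrelevant. Including the half-turn $\Delta$, a syllable of exponent $e$ turns through an angle in $](2e-1)\pi,2e\pi[$. The points end in decreasing order of their next continued fractions $1/(\xi-e)$. Conjugating by the rotation $z\mapsto -z$, we see that $\beta_L\Delta$ is one step of the horseshoe. The same applies to $\beta_R\Delta$.
\end{proof}

By the theorem of J. Franks and R. Williams \cite{FW}, a positive braid containing a full twist realises the braid index of its closure. So $t(\Lambda)$ is an isotopy invariant.

\subsection{Nielsen theory}\label{subsec:Nielsen}

Blow up each point of $S$ to its circle of directions. Then $F^2$ induces a continuous self-map of a compact surface $\Disc_S$. Every fixed point of $F^{2n}$ on $\Disc_S$ traces a loop of degree $n$ in the exterior of $\widehat S$ in the solid torus. We shall use the homotopy invariance of the generalised Lefschetz number \cite{Jiang,Boyland} in the following form.

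\smallskip
\noindent\emph{The sum of the indices of the fixed points of $F^{2n}$ whose loops lie in a given free homotopy class is invariant under isotopy of the closed braid. It may be computed with any map homotopic to $F^2$ on $\Disc_S$.}

\section{Linking numbers in the horseshoe}

\subsection{A lower bound}

\begin{Lemma}\label{Lem:lower}
Let $S$ be the marked set of a modular link $\Lambda$. The loop of a fixed point $x$ of $F^{2n}$ on $\Disc_S$ satisfies $\lk(x,\Lambda)\ge n\,t(\Lambda)$. The inequality is strict if $R^2L^2$ occurs in $\Lambda$.
\end{Lemma}

\begin{proof}
During each of the $2n$ steps, $x$ crosses each strand at least once by Lemma \ref{Lem:cross}. This includes the case of a point on the circle of $s\in S$, which makes $m(s)$ half-turns around $s$.

If $R^2L^2$ occurs, some $s\in S$ has $m(s),m(Fs)\ge3$. If $m(x)\ge2$ then $\cro(x,s)\ge2$, and if $m(Fx)\ge2$ then $\cro(Fx,Fs)\ge2$. Otherwise $x<s$ and $Fx<Fs$, so $\cro(x,s)=2$.
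\end{proof}

\subsection{Linking numbers between fixed points}

From now on, \emph{fixed point} means fixed point of $F^2$. We write $(p,q)$ for the saddle with successive laps $p,q,p,q,\dots$ Its index is $-1$ if $p+q$ is even and $+1$ otherwise. The sink has index $+1$, and counts as a second copy of $(N,N)$ when computing linking numbers with points of smaller laps. The modular knot $R^aL^b$ is $(2a-1,2b-1)$.

We call $\{(p,1)\}$ and $\{(1,q)\}$ the two \emph{arms}. They meet at $(1,1)$.

\begin{Lemma}\label{Lem:fixed}
Distinct fixed points have the following linking numbers.
\begin{enumerate}
\item[(a)] Their linking number is $1$ if and only if they can be written $(p,1)$ and $(1,q)$.
\item[(b)] If $p<r$, then $\lk((p,1),(r,1))=\lfloor p/2\rfloor+1$.
\item[(c)] If $r$ is odd and $q\ge2$, then $\lk((p,q),(r,1))$ equals $\lfloor p/2\rfloor+1$ for $p\le r$, and $(r+3)/2$ for $p>r$.
\end{enumerate}
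\end{Lemma}

\begin{proof}
Apply Lemma \ref{Lem:cross}. In (b), and in (c) for $p\le r$, the two points exchange their order at each step. When their laps agree, this is because odd laps are decreasing. The crossing numbers are therefore $2\lfloor p/2\rfloor+1$ and $1$. In (c) for $p>r$ the order is preserved, and they are $r+1$ and $2$.

For (a), both crossing numbers must be $1$. This means that at each step one of the points has lap $1$ and the order is exchanged. That is the case for $(p,1)$ and $(1,q)$. The only other candidates are $(1,1)$ and $(p,q)$ with $p,q\ge2$, whose order is preserved.
\end{proof}

\subsection{Linking numbers with a rich link}

Let $\Lambda_0\subset\Lambda$ be the union of the components with at least two strands, namely those not of the form $R^aL^b$. For a fixed point $y$ put $\lambda(y)=\lk(y,\Lambda_0)$. For the rest of the paper we write
\[\mu=2M-1.\]

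\begin{Proposition}[Monotonicity]\label{Prop:monotone}
The function $\lambda(p,q)$ is non-decreasing in each variable. If $\Lambda$ is $M$-rich and $p,q\le\mu+2$, then $\lambda(p+1,q)>\lambda(p,q)$ and $\lambda(p,q+1)>\lambda(p,q)$.
\end{Proposition}

\begin{proof}
By symmetry we only treat the first variable. Let $S_0$ be the marked set of $\Lambda_0$. For distinct periodic points $s$ and $y$ with laps $m(s)=2e-1$ and $m(y)=p$, set
\[\kappa(s,y)=\tfrac12\bigl(\cro(s,y)+[s>y]-[Fs>Fy]\bigr).\]
Lemma \ref{Lem:cross} gives
\begin{equation}\label{eq:kappa}
\kappa(s,y)=
\begin{cases}
e-[Fs>Fy] & \text{if } m(s)\le p,\\
(p+1)/2 & \text{if } m(s)>p \text{ and $p$ is odd},\\
p/2+1-[Fs>Fy] & \text{if } m(s)>p \text{ and $p$ is even}.
\end{cases}
\end{equation}
For a fixed point $y$, the brackets in the definition of $\kappa$ cancel over two steps, so that
\[\lambda(y)=\sum_{s\in S_0}\kappa(s,y)+\sum_{r\in FS_0}\kappa(r,Fy).\]

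Let us pass from $y=(p,q)$ to $z=(p+1,q)$. Denote by $J$ the set of points of $FS_0$ lying between $Fy$ and $Fz$.

Since $Fy$ and $Fz$ have the same lap $q$ and $y<z$, no term of the second sum decreases. A point $r\in J$ has lap $q$ and satisfies $y<Fr<z$, so its term increases by $1$. The second sum thus gains at least $\#J$.

In the first sum, replace $[Fs>Fz]$ by $[Fs>Fy]$ in the expression \eqref{eq:kappa} of $\kappa(s,z)$. This alters the total by at most $\#J$. After the replacement, the difference with $\kappa(s,y)$ vanishes when $m(s)\le p+1$. When $m(s)>p+1$, it equals $[Fs<Fy]$ for $p$ odd and $[Fs>Fy]$ for $p$ even. Consequently
\[
\lambda(z)-\lambda(y)\ge
\begin{cases}
\#\{s\in S_0 : m(s)>p+1,\ Fs<Fy\} & \text{if $p$ is odd},\\
\#\{s\in S_0 : m(s)>p+1,\ Fs>Fy\} & \text{if $p$ is even}.
\end{cases}
\]

Suppose now that $\Lambda$ is $M$-rich and $p,q\le\mu+2$. An exponent at least $n=M+2$ gives a lap at least $\mu+4$. For $p$ even, the word $R^nL^n$ provides a point of the second set. For $p$ odd, the word $R^nLR^n$ provides $s$ with $m(s),m(F^2s)\ge\mu+4$ and $m(Fs)=1$. Then $Fs<Fy$: this is clear if $q\ge2$, and follows from $F^2s>y$ if $q=1$.
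\end{proof}

\section{From isotopic links to conjugate braids}

\subsection{Suspension flows}

We need three facts about the Nielsen--Thurston canonical form of a homeomorphism of a compact oriented surface of negative Euler characteristic.
\begin{enumerate}
\item[(T1)] Every periodic point of a periodic or pseudo-Anosov component, in its interior or on its boundary, lies in a fixed point class of negative index for a suitable iterate. This iterate may be chosen to have no class of positive index \cite{JG}.
\item[(T2)] Consider the suspension flow of a periodic or pseudo-Anosov map. An integral cohomology class which is positive on all closed orbits is represented by a fibration over the circle transverse to the flow, and the return map is of the same type. This is D. Fried's theorem, see \cite{Fried}, \cite[Expos\'e 14]{FLP}, and \cite[Appendix A]{Landry} for surfaces with boundary.
\item[(T3)] Cohomologous fibrations of a compact $3$-manifold are isotopic. Isotopic maps which are periodic or pseudo-Anosov are conjugate on the interior of the fibre by a homeomorphism isotopic to the identity (see \cite[Expos\'es 12 and 14]{FLP}; the periodic case is classical). Hence the cohomology class determines such a suspension flow on the interior, up to isotopy and reparametrisation.
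\end{enumerate}

\subsection{Recognising the axis}

\begin{Proposition}\label{Prop:axis}
Let $\Lambda$ and $\Lambda'$ be modular links which are isotopic as oriented links, and suppose that $R^2L^2$ occurs in $\Lambda$. Then the braids of their marked sets are conjugate.
\end{Proposition}

\begin{proof}
After an isotopy we have a single link $\Lambda$ with two braid axes $O$ and $O'$. By \cite{FW}, each component has the same number of strands about both. Put $t=t(\Lambda)$, which we may assume is at least $2$.

Consider a partition $\Lambda=\Lambda_1\sqcup\Lambda_2$ into non-empty sublinks. Applying Lemma \ref{Lem:lower} to a part in which $R^2L^2$ occurs, we get
\begin{equation}\label{eq:nonsplit}
\lk(\Lambda_1,\Lambda_2)>t(\Lambda_1)\,t(\Lambda_2).
\end{equation}
So if we write either braid as $\Delta^2\beta_0$ with $\beta_0$ a positive word, then $\beta_0$ involves all the generators. Hence $\beta_0^{t-1}$ is obtained from $\sigma_1\cdots\sigma_{t-1}$ by inserting positive generators, which cannot lower the fractional Dehn twist coefficient. Both braids therefore have coefficient greater than $1$, as in \cite[Lemma 5.4]{Ito}.

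\emph{A flow having the axis as a closed orbit.} Cut the punctured disc of the first braid along its canonical reduction system, and let $\Sigma$ be the component containing the outer boundary. The canonical form is periodic or pseudo-Anosov on $\Sigma$. Let $Z$ be its mapping torus, a submanifold of the exterior of $\Lambda\cup O$, with its suspension flow.

By (T1) and \S\ref{subsec:Nielsen}, every closed orbit $\gamma$ in $Z$ has a multiple which is freely homotopic to the loop of a periodic point of $F^2$ on $\Disc_S$. Lemma \ref{Lem:lower} yields
\begin{equation}\label{eq:orbits}
\lk(\gamma,\Lambda)>t\,\lk(\gamma,O)\ge t .
\end{equation}
By (T2), the class $\lk(\cdot,\Lambda)$ defines a fibration of $Z$ transverse to the flow. This class vanishes on the meridian of $O$, so the fibres meet the torus around $O$ along meridians. The fibration therefore extends by discs to the manifold $\overline Z$ obtained by filling $O$ back in.

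Let $i/j>1$ be the fractional Dehn twist coefficient in lowest terms, so that $i\ge2$. Each closed orbit on the torus around $O$ meets a meridian $i$ times. Collapsing the meridians gives a flow $\Phi$ on $\overline Z$ having $O$ as a closed orbit. In the pseudo-Anosov case this orbit has at least $i\ge2$ prongs, so the return map is still pseudo-Anosov.

In the periodic case, $\overline Z$ is Seifert fibred and $O$ is an exceptional fibre of order $i$. The base orbifold has Euler characteristic at most $-1+1/i$ if $j=1$, and at most $-1+1/i+1/j$ if $j\ge2$. Both numbers are negative, so the fibre of $\overline Z$ has negative Euler characteristic.

Thus $\overline Z$ is hyperbolic, or Seifert fibred over a hyperbolic orbifold with the same fibre slopes as $Z$ on its boundary. The suspensions of the reducing curves therefore form the canonical torus decomposition of the exterior of $\Lambda$, and $\overline Z$ is one of its pieces.

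The same construction for $O'$ gives a piece $\overline Z{}'$ and a flow $\Phi'$. Indeed, we have only used the positivity of $\lk(\gamma,\Lambda)$, for which the weak inequality in Lemma \ref{Lem:lower} suffices. By an isotopy we may assume that the two torus decompositions coincide.

\emph{The axes lie in the same piece.} Otherwise a torus of the decomposition separates them. Its side away from $O$ is a solid torus $V_1$ braided about $O$, and its side away from $O'$ is a solid torus $V_2$ braided about $O'$. They fill $\Sph^3$, so their cores form a Hopf link. Each $\Lambda_k=\Lambda\cap V_k$ is non-empty and winds at most $t(\Lambda_k)$ times around $V_k$. Hence $\lk(\Lambda_1,\Lambda_2)\le t(\Lambda_1)t(\Lambda_2)$, contradicting \eqref{eq:nonsplit}.

\emph{The axes are isotopic.} The flows $\Phi$ and $\Phi'$ live on the same piece and are associated to the same class. By (T3), the axis $O'$ is isotopic in this piece to a closed orbit of $\Phi$. It links $\Lambda$ exactly $t$ times, whereas by \eqref{eq:orbits} every closed orbit other than $O$ links it more than $t$ times. So $O'$ is isotopic to $O$, with its orientation, in the complement of $\Lambda$. The two closed braids are thus isotopic in the solid torus, and hence conjugate \cite{Morton}.
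\end{proof}

\section{Adjoining two components}

\subsection{Carrying a fixed point along an isotopy}

\begin{Lemma}[Continuation]\label{Lem:continue}
Let $S,S'$ be finite $F^2$-invariant sets, with an isotopy of closed braids from $\widehat S$ to $\widehat{S'}$. Consider a fixed point $y\notin S$. Call a fixed point $x\ne y$ a \emph{rival} if it has the same linking numbers as $y$ with all components of $\widehat S$ other than $x$.

Suppose that every rival lies outside $S$ and has the same index as $y$. Then there is a fixed point $y'\notin S'$ of that index such that the isotopy extends to one between the closed braids of $S\cup\{y\}$ and $S'\cup\{y'\}$.
\end{Lemma}

\begin{proof}
The loop of $y$ is not homotopic into the boundary torus of a component of $\widehat S$. Indeed it has degree one, so that component would be a fixed point, and hence a rival in $S$. The other fixed points on $\Disc_S$ in the free homotopy class of $y$ are therefore rivals. The total index of this class is thus non-zero, with the sign of the index of $y$.

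The corresponding class for $S'$ is not peripheral either, and it has the same total index by \S\ref{subsec:Nielsen}. It contains a fixed point $y'\notin S'$ of the required index. Finally, two sections of a surface bundle over the circle which are freely homotopic are homotopic through sections. So the image of the strand of $y$ is isotopic to that of $y'$, as a strand in the complement of $\widehat{S'}$.
\end{proof}

\subsection{The auxiliary components}

Let $u=(\mu,1)$ and $c=(\mu+2,\mu+2)$ be the fixed points representing $R^ML$ and $R^{M+1}L^{M+1}$.

\begin{Proposition}\label{Prop:frame}
Let $\Lambda,\Lambda'$ be modular links whose marked sets $S,S'$ have conjugate braids, with $\Lambda$ being $M$-rich. After possibly exchanging the letters in $\Lambda'$, there is a saddle $c'=(p,q)$ with $p,q>\mu$, and an isotopy from the closed braid of $S\cup\{u,c\}$ to that of $S'\cup\{u,c'\}$ which takes $S$ to $S'$, $u$ to $u$, and $c$ to $c'$.
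\end{Proposition}

\begin{proof}
We adjoin to $S$, in this order, the fixed points
\[
g_1=(1,1),\quad g_2=(2,1),\quad u_1=(\mu,1),\quad u_2=(\mu+2,1),\quad v_1=(1,\mu),\quad v_2=(1,\mu+2),\quad c.
\]
Here we assume $\lambda(2,1)\le\lambda(1,2)$. In the other case, interchange the two coordinates throughout this construction, which does not affect the set of the last five points.

A point which already belongs to $S$ needs no treatment. Its partner is the corresponding component of $\Lambda'$, and both have odd laps, hence index $-1$. For the other points we check the hypothesis of Lemma \ref{Lem:continue}. A rival $x$ of $y$ satisfies $\lambda(x)=\lambda(y)$. By Proposition \ref{Prop:monotone}, it is therefore \emph{incomparable} with $y$ for the coordinatewise order. We combine this with Lemma \ref{Lem:fixed}.
\begin{itemize}
\item Every fixed point is comparable with $g_1$, which thus has no rival.
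\item A rival of $g_2$ has the form $(1,q)$ with $q\ge2$. Since $\lambda(1,3)>\lambda(1,2)\ge\lambda(g_2)$, it can only be $(1,2)$. This point has the same index as $g_2$, and is not marked because it has an even lap.
\item A rival of $u_k$ is neither $g_1$ nor $g_2$, and links them once and twice respectively. It then has the form $(p,1)$, so it is comparable with $u_k$. There is thus no rival.
\item A rival of $v_k$ is not $g_1$. It is not $g_2$ either, because $\lk(g_2,u_1)=2$ whereas $\lk(v_k,u_1)=1$. So it links both $g_1$ and $g_2$ once, has the form $(1,q)$, and is comparable with $v_k$. There is thus no rival.
\item A rival of $c$ is none of the previous points, which are comparable with $c$. It links $g_1$ twice, so it is some $(p,q)$ with $p,q\ge2$. It links $u_2$ and $v_2$ exactly $(\mu+3)/2$ times, which forces $p,q\le\mu+2$. There is thus no rival.
\end{itemize}

We obtain distinct fixed points $u_1',u_2',v_1',v_2',c'$ of index $-1$. They have the same mutual linking numbers as the unprimed points, and the function $\lambda'$ of $\Lambda'$ takes on them the same values as $\lambda$. It remains to identify them.

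We have $\lk(u_k',v_l')=1$ and $\lk(u_1',u_2')=\lk(v_1',v_2')=M\ge2$. By Lemma \ref{Lem:fixed}(a), these four points lie on the arms and differ from $(1,1)$, with the $u_k'$ on one arm and the $v_l'$ on the other. After exchanging the letters in $\Lambda'$ if necessary, we have $u_k'=(p_k,1)$, where $p_k$ is odd because the index is $-1$.

Since $\lambda'(u_1')<\lambda'(u_2')$ and $\lambda'$ is non-decreasing, we have $p_1<p_2$. Lemma \ref{Lem:fixed}(b) gives $\lfloor p_1/2\rfloor+1=M$, so $u_1'=(\mu,1)=u$. Likewise $v_1'=(1,\mu)$.

Finally, $c'$ links both $u_1'$ and $v_1'$ exactly $M+1$ times. A point on an arm links them at most $M$ times, so $c'=(p,q)$ with $p,q\ge2$. Lemma \ref{Lem:fixed}(c) then gives $p,q>\mu$.
\end{proof}

\section{Reading the exponents in a free group}

\subsection{The word of a component}

Let $u=(\mu,1)$, and in this paragraph let $c=(p,q)$ be any saddle with $p,q>\mu$. Consider a modular knot $A$ distinct from $u$ and $c$, and follow one of its strands $s$ until it closes up. We measure time in steps, so that $R$-syllables occur at even times, and we denote the moving points by the same letters. At all integer times we have $u<c$, and the laps of $s$ and $u$ are odd.

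The ratio
\[w=\frac{s-u}{c-u}\]
describes a loop in $\C\setminus\{0,1\}$, whose free homotopy class is invariant under isotopy of the closed braid. The fundamental group of $\C\setminus\{0,1\}$ is freely generated by two loops based in $\C\,\setminus\,]-\infty,1]$. The first one, $\X$, crosses $]-\infty,0[$ upwards. The second one, $\Y$, crosses $]0,1[$ downwards. We obtain a conjugacy class $W(A)$ in the free group on $\X,\Y$.

\begin{Proposition}\label{Prop:word}
Either $W(A)$ is a power of $\X$ or of $\Y$ and $A$ has no small $R$-syllable, or else
\[W(A)=\X^{\alpha_1}\Y^{\beta_1}\cdots\X^{\alpha_r}\Y^{\beta_r}\qquad\text{with all }\alpha_i,\beta_i\ge1 .\]
In the latter case, the exponents $\alpha_i\ge2$ correspond in cyclic order to the small syllables $R^a$ of $A$, with $\alpha_i=M+1-a$. If such a syllable is followed by $L^b$ and then by a small $R$-syllable, then $\min(\beta_i,M)=\min(b,M)$.
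\end{Proposition}

\begin{proof}
\emph{One step.} The leftmost of the three points turns on the largest circle, so it stays off the segment joining the other two. The compression is affine, so this remains true until the last instant. Hence, except possibly at the end of the step, $w$ avoids $[0,1]$ if the step begins with $s<u$, and avoids $]-\infty,0]$ if it begins with $s>u$.

The leftmost point has an odd lap, so it finishes its rotation in the upper half-plane. If it lands between the other two, it therefore arrives from above the segment joining them. Thus a step of the first kind which ends in $]0,1[$ arrives there from above, and a step of the second kind which ends in $]-\infty,0[$ arrives there from below.

\emph{The runs.} Split the integer times into maximal runs on which $s<u$, and maximal runs on which $s>u$. At an odd time $u$ has lap $1$, which is decreasing. So $s<u$ at an odd time implies $s>u$ at the next time. At a small $R$-syllable we have $s<u$, and therefore $s>u$ at the previous time. If there is only one run, then $A$ has no small $R$-syllable, and $w$ avoids one of the two cuts. This is the first alternative.

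Otherwise, cut the loop just before the end of each step in which $s$ and $u$ exchange their order. A run with $s<u$ then contributes a power $\X^\alpha$, and a run with $s>u$ contributes a power $\Y^\beta$.

Over a run with $s<u$, the argument of $w$ goes from $-\pi$ to $-2\pi\alpha$. Over a run with $s>u$, the argument of $w-1=(s-c)/(c-u)$ goes from $\iota\pi$ to $(2\beta-1)\pi$, where $\iota=[s<c]$ at the beginning of the run. Summing over the steps of the run, we get respectively
\begin{equation}\label{eq:exponents}
2\alpha-1=\sum\bigl(\cro(u,c)-\cro(s,u)\bigr)
\qquad\text{and}\qquad
2\beta-1=\iota+\sum\bigl(\cro(s,c)-\cro(u,c)\bigr).
\end{equation}
Here $\cro(u,c)=m(u)+1$, which is $2M$ at even times and $2$ at odd times.

\emph{The exponents of $\X$.} A run with $s<u$ cannot continue beyond an odd time, so there are three cases. We apply Lemma \ref{Lem:cross} to each.
\begin{itemize}
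\item A single even time, with syllable $R^a$. Then $a\le M$ and $\cro(s,u)=2a-1$, so $\alpha=M+1-a$.
\item An even time with syllable $R^a$, and the next odd time. The first step preserves the order of $s$ and $u$, so their laps differ and $a<M$. The values of $\cro(s,u)$ are $2a$ and $1$, so again $\alpha=M+1-a$.
\item A single odd time. Then $\cro(s,u)=1$ and $\alpha=1$.
\end{itemize}
Every small $R$-syllable begins such a run, which proves the assertions about the $\alpha_i$.

\emph{The exponents of $\Y$.} In a step beginning with $s>u$ we have $\cro(s,c)\ge m(u)+1$. This is clear if $m(s)>m(u)$, since $m(c)>m(u)$ too. If $m(s)=m(u)$, then $s<c$ before the step and $s<u<c$ after it, so $\cro(s,c)=m(u)+1$. The second sum in \eqref{eq:exponents} thus has non-negative terms, and $\beta\ge1$.

A syllable $L^b$ between two small $R$-syllables forms a run by itself, at the end of which $s<c$. If also $s<c$ at its beginning, then $\iota=1$ and $\cro(s,c)=2b$, so $\beta=b$. Otherwise $2b-1\ge q>\mu$, and $\cro(s,c)$ is odd and greater than $\mu$. In that case $b>M$ and $\beta\ge M$.
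\end{proof}

\subsection{Rigidity of rich links}

\begin{proof}[Proof of Theorem \ref{Thm:rigid}]
After applying the inversion if necessary, the links are isotopic as oriented links. Their braids are conjugate by Proposition \ref{Prop:axis}, so we may apply Proposition \ref{Prop:frame}. The resulting isotopy defines a bijection $A\mapsto A'$ preserving the numbers of strands, which proves (1).

If $A$ is $u$ or $c$, then neither $A$ nor $A'$ has a small $R$-syllable. For any other component, the class $W(A)$ computed with $(u,c)$ equals the class $W(A')$ computed with $(u,c')$. Positive words are cyclically reduced, so conjugate ones differ by a cyclic permutation. Statements (2) and (3) now follow from Proposition \ref{Prop:word}.

If all the syllables of $A$ are small, then all the $R$-syllables of $A'$ are small by (1) and (2), and (3) gives $A'=A$.
\end{proof}

\section{The link of a real quadratic order}

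\subsection{Quadratic estimates}

The cyclic permutations of the words of $\Lambda_D$ are matrices whose two fixed points have opposite signs. These fixed points are the roots of a form $(a,b,c)$ of discriminant $D$ with $a>0>c$, and distinct permutations give distinct forms. Such a form has $|b|<\sqrt D$ and $a\mid (D-b^2)/4$, and its roots have absolute value less than $\sqrt D$. By the divisor bound,
\begin{equation}\label{eq:letters}
\text{the total number of letters in $\Lambda_D$ is } O_\epsilon(D^{1/2+\epsilon}).
\end{equation}

Let $h$ be the number of components of $\Lambda_D$ and $\ell_D$ their total length. They all have the same length. The class number formula and Siegel's theorem give $\ell_D\gg_\epsilon D^{1/2-\epsilon}$, see \cite[\S2]{ELMV}. The length of a component $A$ is $2\sum_k\log\xi_k\le 2t(A)\log D$, whence
\begin{equation}\label{eq:trip}
t(A)\gg_\epsilon D^{1/2-\epsilon}/h .
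\end{equation}

\begin{Lemma}[Separation]\label{Lem:separation}
Let $A,A'$ be modular knots with discriminants at most $T$. Suppose that their periodic words share $2r$ consecutive syllables, beginning with an $R$-syllable. If $4^{r-1}>T^6$, then $A=A'$.
\end{Lemma}

\begin{proof}
The continued fractions $\xi,\xi'$ attached to the first of these syllables share $2r$ partial quotients, so $|\xi-\xi'|\le4^{1-r}$. If they were distinct, the resultant of their irreducible quadratic polynomials would be a non-zero integer. The above bounds on leading coefficients and roots would give
\[1\le (T/4)^4\,(2\sqrt T)^3\,|\xi-\xi'|\le T^6\,4^{1-r},\]
which is false. Hence $\xi=\xi'$ and $A=A'$.
\end{proof}

\subsection{Richness from equidistribution}

We use the quantitative form of W. Duke's theorem \cite{Duke} proved by J. Jung and N. Sardari \cite[Theorem 1.6]{JS}. For smooth functions $\psi$ supported in a fixed compact subset of $\U$, it states that
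\begin{equation}\label{eq:Duke}
\frac1{\ell_D}\int_{\Lambda_D}\psi=\int_{\U}\psi+O_\epsilon\bigl(D^{-25/512+\epsilon}\,\|\psi\|_{W^{6,\infty}}\bigr),
\end{equation}
where $\U$ carries its invariant probability measure.

\begin{Proposition}\label{Prop:rich}
For $D$ large enough, $\Lambda_D$ is $M$-rich with $M=\lfloor D^{1/1500}\rfloor$.
\end{Proposition}

\begin{proof}
Put $n=M+2$ and consider
\[P=RL\cdot R^nLR^nL^nRL^nR^n .\]
This word contains the four words in the definition of richness. It cannot occur in a component $R^aL^b$, because it contains complete $L$-syllables of different exponents. So it suffices to show that $P$ occurs in $\Lambda_D$.

The entries of the matrix $P$ are $O(n^5)$. Hence the interval $P(]0,\infty[)\subset\,]1,2[$ has length $\gg n^{-10}$. If a lift of a closed geodesic goes from a negative number to a point of this interval, then $P$ occurs in its word.

Use as coordinates on the unit tangent bundle of the hyperbolic plane the two endpoints of the geodesic and the time elapsed since it crossed the imaginary axis. The box
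\[]-2,-1[\ \times\ P(]0,\infty[)\ \times\ ]0,1[\]
lies in a fixed compact subset of this chart. It supports a smooth non-negative function with integral $\gg n^{-10}$, whose derivatives of order at most $6$ are $O(n^{60})$. Summing over $\PSL_2(\Z)$ gives a function $\psi$ on $\U$ with the same bounds.

Since $70/1500<25/512$, the main term of \eqref{eq:Duke} exceeds the error term for large $D$. So $\Lambda_D$ meets the image of the box.
\end{proof}

\subsection{Recognising the discriminant}

\begin{proof}[Proof of Theorem \ref{Thm:classes}]
Take $M$ as in Proposition \ref{Prop:rich} and apply Theorem \ref{Thm:rigid} to $\Lambda_D$ and $\Lambda'$. The two symmetries permute the components of $\Lambda_D$, so applying them to $\Lambda'$ does not affect the conclusion.

Let $B(A)$ be the number of non-small syllables of a component $A$. Call an $R$-syllable of $A$ \emph{good} if the following four syllables are small: itself, the next two syllables of $A$, and the first $R$-syllable after its partner in $A'$. By statements (1) and (2) of Theorem \ref{Thm:rigid}, the words $A$ and $A'$ have the same number of non-small $R$-syllables. Hence at most $4B(A)$ of the $R$-syllables of $A$ are not good.

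Let $r=\lceil5D^\eta\rceil+1$. If $4rB(A)<t(A)$, then the periodic word $A^\infty$ has $r$ consecutive good $R$-syllables. By statements (2) and (3), the periodic words of $A$ and $A'$ then share $2r$ consecutive syllables. For large $D$ both discriminants are at most $T=\exp(D^\eta)$, and $4^{r-1}>T^6$. Lemma \ref{Lem:separation} gives $A'=A$.

By \eqref{eq:letters} we have $\sum_A B(A)\ll_\epsilon D^{1/2+\epsilon}/M$. Together with \eqref{eq:trip}, this bounds the number of components with $A'\ne A$ by
\[\sum_A\frac{4rB(A)}{t(A)}\ \ll_\epsilon\ h\,D^{\eta-1/1500+2\epsilon}.\]
Since $2\eta<1/1500$, this is less than $hD^{-\eta}$ for $\epsilon$ small and $D$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Choose $D_0$ so that, for all $D\ge D_0$, Theorem \ref{Thm:classes} holds and $D\le\exp(D^\eta)$. Suppose that $\Lambda_D$ and $\Lambda_{D'}$ are isotopic. Exchanging their roles if necessary, we have $D\ge D'$ and $D\ge D_0$. By Theorem \ref{Thm:classes} the two links have a conjugacy class in common, so $D=D'$.
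\end{proof}

\section{Further directions of research}

\subsection{The exceptional discriminants}

Our proof says nothing about the links which are not rich. The coincidences given in the introduction come from lengthening extremal syllables, which affects at most two components.

\begin{Question}
If $\Lambda_D$ and $\Lambda_{D'}$ are isotopic with $D\ne D'$, must they have at most two components?
\end{Question}

\subsection{Knots and groups}

Theorem \ref{Thm:main} is a statement about knots when the narrow class number is one. Theorem \ref{Thm:rigid} applies to any single rich component, but \eqref{eq:Duke} does not say which components are rich. Besides, we used the meridians of the link throughout, by way of linking numbers.

\begin{Question}
For fields of large regulator, does the knot of the principal class determine the field? Is a large discriminant $D$ determined by the abstract group $\pi_1(\Sph^3\setminus\Lambda_D)$?
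\end{Question}

\end{document}
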